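\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate,booktabs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^3}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\bz}{\mathbf z}
\newcommand{\kp}{\mathsf p}
\newcommand{\kq}{\mathsf q}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lp}{\lessapprox}
\newcommand{\sL}{\mathscr L}
\newcommand{\sA}{\mathscr A}
\newcommand{\sD}{\mathscr D}
\newcommand{\sQ}{\mathscr Q}
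\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\Div}{div}
\allowdisplaybreaks

\begin{document}

\title[The Landau equation as a weak-coupling limit]{The Landau equation as a weak-coupling limit of Newtonian particles with vanishing noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N=\eps^{-3}$. We study $N$ particles on the three-dimensional torus in the weak-coupling scaling,
$$
\dd X^i_t=V^i_t\,\dd t+\kappa\,\dd L^i_t,\qquad
\dd V^i_t=-\eps^{-1/2}\sum_{j\ne i}\nabla\phi\Big(\frac{X^i_t-X^j_t}{\eps}\Big)\dd t,
$$
where $\phi$ is a smooth radial potential of finite range and the $L^i$ are independent Cauchy processes. No noise acts on the velocities. There is a universal $\gamma>0$ such that, if $\kappa\to0$ and $\kappa\ge\eps^\gamma$, the empirical measure converges at rate $O(\kappa)$ to the solution of the nonlinear, spatially inhomogeneous Landau equation. The convergence holds on every time interval on which that solution is smooth and decays in velocity. We need no smallness of the data, no closeness to equilibrium and no sign condition on $\phi$. The proof treats the force as a distributional drift and removes it by a many-body Zvonkin transformation. The case $\kappa=0$ is not covered.
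\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a nonzero radial function $\phi\in C_c^\infty(\R^3)$ supported in the open unit ball. For $N\in\mathbb N$ put $\eps:=N^{-1/3}$, and consider the following particle system in $E:=\T\times\R^3$, where $\T=\R^3/\mathbb Z^3$:
\begin{equation}\label{SDE}
\dd X^i_t=V^i_t\,\dd t+\kappa\,\dd L^i_t,\qquad
\dd V^i_t=\sum_{j\ne i}K(X^i_t-X^j_t)\,\dd t,\qquad i=1,\dots,N.
\end{equation}
Here $K:=-\sqrt\eps\,\nabla\phi_\eps$, where $\phi_\eps$ is the periodization of $\phi(\cdot/\eps)$. The $L^i$ are independent isotropic Cauchy processes, $\E\e^{{\rm i}\xi\cdot L^i_t}=\e^{-t|\xi|}$. The drift is Lipschitz for each $N$, so \eqref{SDE} has a unique strong solution $Z^i=(X^i,V^i)$. Its empirical measure is $\mu^N_t:=\frac1N\sum_i\delta_{Z^i_t}$.

For $\kappa=0$, \eqref{SDE} is Newton's equation in the weak-coupling scaling. A long-standing conjecture of kinetic theory (see \cite{Sp,BPS}) says that $\mu^N_t$ converges to the solution of the Landau equation
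\begin{equation}\label{Lan}
\partial_tf+v\cdot\nabla_xf=Q(f,f),
\end{equation}
where
$$
Q(g,f)(v):=\Div_v\int_{\R^3}a(v-v')\big(g(v')\nabla f(v)-f(v)\nabla g(v')\big)\dd v'
$$
and, with $\hat\phi(k)=\int\e^{-{\rm i}k\cdot x}\phi(x)\dd x$,
\begin{equation}\label{aa}
a(w):=\frac{\beta}{|w|}\Big(\mathbb I-\frac{w\otimes w}{|w|^2}\Big),\qquad
\beta:=\frac1{8\pi}\int_0^\infty r^3|\hat\phi(r)|^2\dd r .
\end{equation}
Our purpose is to prove this convergence in the presence of a noise that disappears in the limit. Olla, Varadhan and Yau \cite{OVY} treated the Euler limit of Hamiltonian particles in this spirit.

A look at the scales explains both the difficulty and the choice of noise. A particle has $O(1)$ neighbours within the range of the potential. An encounter lasts a time of order $\eps$ and changes the velocity by $O(\sqrt\eps)$, and there are about $\eps^{-1}$ encounters per unit time. The force is large as a function and small as a distribution:
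\begin{equation}\label{scal}
\|K\|_\infty\asymp\eps^{-1/2},\qquad \|K\|_{W^{-1,\infty}}\lesssim\eps^{1/2}.
\end{equation}
The Cauchy process scales like a straight line: $(\lambda^{-1}L_{\lambda t})_{t\ge0}$ has the law of $L$. In any time $t$, free flight therefore moves a particle by a distance of order $t$, and the noise moves it by a distance of order $\kappa t$. As $\kappa\to0$, the noise is negligible compared with free flight on all scales, from a single encounter to the size of the torus.

The table lists the earlier results on this limit that are known to us.

\begin{center}\small
\begin{tabular}{l|l|l}\toprule
Microscopic model & Result & References\\\midrule
One particle in a given random field & linear Landau equation & \cite{KP,DGL}\\
Newton's equations & consistency at $t=0$ & \cite{BPS}\\
Truncated BBGKY hierarchy & nonlinear, homogeneous & \cite{VW,Wi}\\
Dilute gas in equilibrium & linearized Landau equation & \cite{LB}\\
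Kac's velocity diffusion & nonlinear, homogeneous & \cite{MPS,FW,Ta}\\\bottomrule
\end{tabular}
\end{center}

\begin{itemize}
\item In \cite{KP,DGL} the medium does not react to the particle, so the limit equation is linear.
\item Bobylev, Pulvirenti and Saffirio \cite{BPS} showed that the particle hierarchy agrees with \eqref{Lan} to first order in time. Vel\'azquez and Winter \cite{VW,Wi} obtained the Landau equation, for data near a Maxwellian, from closed equations in which higher correlations are discarded.
\item Le Bihan \cite{LB} treated equilibrium fluctuations in a dilute regime with grazing collisions. In the related mean-field scaling, Duerinckx and Saint-Raymond \cite{DS} identified the Lenard--Balescu correction for times much shorter than the relaxation time.
\item For Kac's model, propagation of chaos in the Coulomb case is due to Feng and Wang \cite{FW} and Tabary \cite{Ta}. That model has no positions, and the matrix \eqref{aa} is part of its definition.
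\end{itemize}

\subsection{Main results}
For integers $n,l\ge0$ and a function $u$ on $E$, let
$$
\|u\|_{n,l}:=\sum_{|\alpha|\le n}\|\la v\ra^l\partial^\alpha_{x,v}u\|_\infty,\qquad \la v\ra:=(1+|v|^2)^{1/2}.
$$
For finite measures on $E$ let $\mathsf d(\mu,\nu):=\sup\{|\la\mu-\nu,\varphi\ra|:\|\varphi\|_{C^1_b}\le1\}$. Given $T>0$ and $n_0\in\mathbb N$, we use the following assumption.
\begin{itemize}
\item[{\bf(H)}] $f\ge0$ is a classical solution of \eqref{Lan} on $[0,T]$ with $\sup_{t\le T}\|f_t\|_{n_0,n_0}<\infty$, and $f_0$ is a probability density with finite velocity moments of all orders.
\end{itemize}

\begin{theorem}[Weak-coupling limit]\label{Main}
There are universal constants $\gamma\in(0,1)$ and $n_0\in\mathbb N$ with the following property. Assume {\bf(H)}, and let $Z^1_0,\dots,Z^N_0$ be i.i.d.\ with density $f_0$ and independent of the noise. Then there is $C=C(\phi,f,T)$, and for each $D>0$ there is $C_D=C_D(\phi,f,T)$, such that for all $N$ and all $\kappa\in[\eps^\gamma,1]$,
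$$
\PP\Big(\sup_{t\in[0,T]}\mathsf d(\mu^N_t,f_t)>C\kappa\Big)\le C_D\,\eps^D .
$$
In particular, if $\kappa=\kappa_N\to0$ and $\kappa_N\ge\eps^\gamma$, then for all $k\in\mathbb N$ and $t\le T$ the law of $(Z^1_t,\dots,Z^k_t)$ converges weakly to $f_t^{\otimes k}$.
\end{theorem}

\begin{remark}
The limit equation contains no trace of the noise. Velocities change only through the pair forces, and \eqref{aa} is the kernel predicted for the deterministic system. To our knowledge, this is the first derivation of the nonlinear Landau equation from pair forces on a kinetic time interval, with or without a vanishing noise. Section~\ref{S6} gives classes of data for which $T$ is arbitrary.
\end{remark}

\begin{remark}
The theorem does not prove the conjecture for $\kappa=0$. The exponent $\gamma$ is small and we have not optimized it. The Cauchy scaling is also essential to the proof: it makes the velocity derivatives of the free transition density comparable to the density, uniformly in time (see \eqref{ker}). A Brownian noise of the same microscopic strength lacks this property.
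\end{remark}

The proof has two main ingredients.
\begin{itemize}
\item Proposition \ref{Zv} expands the generator pointwise on every configuration without dense clusters or fast particles. The Landau operator appears in this expansion with an error $\eps^{1/6}$, up to a small power of $\eps^{-1}$. No hierarchy of correlations is needed.
\item Proposition \ref{Stab} is a stability estimate for measure-valued approximate solutions, uniform in $x$. It shows that dense clusters do not form, which closes the argument.
\end{itemize}

\subsection{Comparison with related works}
\noindent{\bf Distributional drifts.} We view the force as a distribution, following Hao and Zhang \cite{HZ}, who study SDEs with distributional drifts, including particle systems with kernels in $W^{-1,\infty}$ and $N$ fixed. They control the time integral of a distribution along the process by solving a backward Kolmogorov equation with that distribution as its source. This yields Krylov estimates in norms of negative order and, in the subcritical case, a Zvonkin transformation that removes the drift. In view of \eqref{scal}, our first corrector plays a similar role for the force in \eqref{SDE}, with bounds uniform in $N$. In the subcritical setting of \cite{HZ} the drift contributes a process of zero energy. Here the action of the force on the corrector has a nonzero limit, which is the collision operator. Our second corrector belongs to the perturbed test function method \cite{PSV}.

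\smallskip\noindent{\bf Weak noise.} Besides \cite{OVY}, we mention the work of Staffilani and Tran \cite{ST} on wave turbulence. Their noise randomizes phases and leaves amplitudes unchanged. Ours plays a similar role, with positions in place of phases.

\smallskip\noindent{\bf Mean-field limits.} Recent results for singular forces, such as \cite{BJS,DJ,NN}, concern the scaling in which collisions disappear. From the mean-field literature we borrow the use of a mollified empirical measure \cite{Oe} and of a bootstrap on an event of high probability \cite{LP}.

\subsection{Organization of the paper}
Section~\ref{S2} contains estimates for free flight and for the collision kernel. Section~\ref{S3} is deterministic and studies the kinetic equation at fixed $\kappa$. Section~\ref{S4} constructs the Zvonkin transformation, and Section~\ref{S5} proves Theorem~\ref{Main}. Section~\ref{S6} gives examples. The appendix contains a linear estimate.

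We set
$$
M:=\eps^{-\gamma},\qquad\tau:=\eps^{2/3},
$$
and always assume $M^{-1}\le\kappa\le1$ and that $\eps$ is small. We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $\eps$ and $\kappa$. We write
$$
A\lp B\quad\text{if}\quad A\lesssim M^cB\ \text{ for an absolute exponent $c\ge1$ independent of $\gamma$.}
$$
For example, $\log(1/\eps)\lp1$. Only finitely many such exponents occur. We choose $\gamma$ so that
\begin{equation}\label{gam}
M^c\le\eps^{-1/700}\quad\text{for all of them},
\end{equation}
and we take $n_0:=50+\lceil1/\gamma\rceil$. Finally, fix $\zeta\in C_c^\infty(B_2;[0,1])$ with $\zeta=1$ on $B_{3/2}$, and put $\zeta_R(v):=\zeta(v/R)$.

\section{Preliminaries}\label{S2}

\subsection{Cauchy kernels and free flight}
Let $\kq_r(x):=\pi^{-2}r(r^2+|x|^2)^{-2}$ be the density of $L_r$, and let $\kp_r$ be its periodization. Both families are convolution semigroups. The explicit formula gives
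\begin{equation}\label{cau}
\begin{gathered}
|\partial_r^i\nabla^j\kq_r|\lesssim r^{-i-j}\kq_r,\qquad
\kq_r(x+y)\lesssim(1+|y|/r)^4\kq_r(x),\\
\kq_{r'}\le\max\{(r/r')^3,r'/r\}\,\kq_r .
\end{gathered}
\end{equation}
The same bounds hold for $\kp_r$, and $\|\kp_r\|_\infty\lesssim1+r^{-3}$.

Put $\Lambda:=(-\Delta_x)^{1/2}$. The generator of \eqref{SDE} is $\sL=\sL_0+\sA$, where
$$
\sL_0:=\sum_i(v_i\cdot\nabla_{x_i}-\kappa\Lambda_{x_i}),\qquad
\sA:=\sum_iF_i\cdot\nabla_{v_i},\qquad F_i:=\sum_{j\ne i}K(x_i-x_j).
$$
For one particle, $\sL_0$ generates the semigroup
$$
P_\sigma G(x,v)=\int_{\T}\kp_{\kappa\sigma}(y-x-\sigma v)G(y,v)\,\dd y .
$$
We use the same symbols $\sL_0$ and $P_\sigma$ for any number of particles, and write $P^*_\sigma$ for the adjoint. For a function $G$ on $E^k$, let $|G|_b$ be the pointwise sum of the absolute values of all its velocity derivatives of order $0,\dots,b$. Let $\kp_\sigma*G$ denote convolution in each of its position variables.

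\begin{lemma}\label{Free}
For $|v|\le4M$ and $i,j,b\le40$,
\begin{equation}\label{ker}
\big|\partial_\sigma^i\nabla_x^j\nabla_v^b\,[\kp_{\kappa\sigma}(y-x-\sigma v)]\big|\lp\sigma^{-i-j}\kp_\sigma(y-x),
\end{equation}
and likewise for $\kq$. For $G$ on $E^k$ with $k\le3$, and all velocities bounded by $4M$,
\begin{equation}\label{sem}
|P_\sigma\nabla_x^jG|_b=|\nabla_x^jP_\sigma G|_b\lp\sigma^{-j}\,\kp_\sigma*|G|_b .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{cau}, a derivative of the kernel in $v$, $x$ or $\sigma$ costs a factor $\kappa^{-1}$, $(\kappa\sigma)^{-1}$ or $M(\kappa\sigma)^{-1}$, respectively. Also $\kp_{\kappa\sigma}(y-x-\sigma v)\lesssim\kappa^{-3}M^4\kp_\sigma(y-x)$. This proves \eqref{ker}, and \eqref{sem} follows by Leibniz's rule.
\end{proof}

\begin{definition}
A positive measure $\lambda$ on $E$ is \emph{$D$-spread} if it is supported in $\{|v|\le M\}$ and $\lambda(B\times\R^3)\le D$ for every open ball $B$ of radius $\eps$. A configuration $\bz\in E^N$ is \emph{regular} if $\sum_j\delta_{z_j}$ is $2M$-spread.
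\end{definition}

If $\lambda$ is $D$-spread, so are its spatial translates, and hence so is $\kp_\sigma*\lambda$. Moreover,
\begin{equation}\label{spr}
P_\sigma^*\lambda\lp\kp_\sigma*\lambda,\qquad
\int\kp_r(x-x_0)\,\lambda(\dd z)\lesssim DN\quad(r\ge\eps).
\end{equation}
For the second bound, use $\kp_r(x-x_0)\lesssim N\int_{|y-x|<\eps}\kp_r(y-x_0)\dd y$ and Fubini's theorem. On a regular configuration we have
\begin{equation}\label{force}
\max_i|F_i|\lp\eps^{-1/2}.
\end{equation}

\subsection{The collision kernel}
Let $R_1(y):=\int\nabla\phi(y')\otimes\nabla\phi(y'+y)\,\dd y'$. This is an even, symmetric matrix-valued function supported in $B_2$, with Fourier transform $k\otimes k\,|\hat\phi(k)|^2$. Therefore
$$
\int_0^\infty R_1(\sigma w)\,\dd\sigma=\frac1{8\pi^2|w|}\int_{w^\perp}k\otimes k\,|\hat\phi(k)|^2\dd k=a(w).
$$
Put $a_\kappa:=\kq_{2\kappa}*a$. Substituting $y=\sigma y'$, we get
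\begin{equation}\label{ak}
\int_0^\infty\!\!\int_{\R^3}\kq_{2\kappa\sigma}(y-\sigma w)\,\eps^{-1}R_1(y/\eps)\,\dd y\,\dd\sigma=a_\kappa(w).
\end{equation}
The matrix $a_\kappa$ is nonnegative, and $\|\nabla^ja_\kappa\|_\infty\lesssim\kappa^{-1-j}$. With convolutions taken in $v$, define
$$
A_\kappa[g]:=a_\kappa*g,\qquad b_\kappa[g]:=\Div_vA_\kappa[g],\qquad c_\kappa[g]:=8\pi\beta\,\kq_{2\kappa}*g .
$$
Let $Q_\kappa$ be $Q$ with $a$ replaced by $a_\kappa$. Since $\Div\Div a=-8\pi\beta\delta_0$,
$$
Q_\kappa(g,h)=A_\kappa[g]:\nabla_v^2h+c_\kappa[g]h,\qquad \la Q_\kappa(g,h),u\ra=\la h,\sQ_gu\ra,
$$
where
\begin{equation}\label{Qg}
\begin{aligned}
\sQ_gu(x,v)&:=A_\kappa[g]:\nabla_v^2u+2b_\kappa[g]\cdot\nabla_vu\\
&=\int(\nabla_v-\nabla_{v'})\cdot\big(a_\kappa(v-v')\nabla_vu(x,v)\big)\,g(x,\dd v').
\end{aligned}
\end{equation}
Since $|a(w)|\lesssim|w|^{-1}$, the following bound has no loss in $\kappa$:
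\begin{equation}\label{coef}
\|A_\kappa[g]\|_{n,0}+\|c_\kappa[g]\|_{n,0}\lesssim\|g\|_{n,4}.
\end{equation}

For a family $g=(g(x))_{x\in\T}$ of distributions in $v$ supported in $\{|v|\le2M\}$, define
$$
\|g\|_{(j)}:=\sup_{x\in\T}\ \sup_{\|\eta\|_{C^j_b(\R^3)}\le1}|\la g(x),\eta\ra| .
$$
These norms decrease with $j$.

\begin{lemma}\label{Neg}
For such families and $j,j'\le40$,
\begin{equation}\label{bil}
\|P^*_\sigma g\|_{(j)}\lp\|g\|_{(j)},\qquad
\|Q_\kappa(g,h)\|_{(j+2)}\lp\|g\|_{(j')}\|h\|_{(j)}.
\end{equation}
If $\|g\|_{(0)}\lp1$ and $\|g\|_{(40)}\le\eps^{1/8}$, then
\begin{equation}\label{interp}
\|g\|_{(1)}\lp\eps^{1/320}.
\end{equation}
\end{lemma}
\begin{proof}
We have $\la P_\sigma^*g(x_0),\eta\ra=\int\la g(x),\kp_{\kappa\sigma}(x_0-x-\sigma\,\cdot)\,\eta\zeta_{2M}\ra\dd x$. By \eqref{ker}, the last test function has $C_b^j$ norm $\lp\kp_\sigma(x_0-x)\|\eta\|_{C^j_b}$. This gives the first bound. The bounds on $\nabla^ja_\kappa$ give $\|\sQ_g\eta(x,\cdot)\|_{C^j_b}\lp\|g\|_{(j')}\|\eta\|_{C_b^{j+2}}$, which proves the second. Mollifying $\eta$ at scale $\delta\le1$ yields $\|g\|_{(1)}\lesssim\delta\|g\|_{(0)}+\delta^{-39}\|g\|_{(40)}$. Take $\delta=\eps^{1/320}$.
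\end{proof}

\section{A study of the regularized Landau equation}\label{S3}

We shall compare the particles with a solution of
\begin{equation}\label{Lk}
\partial_tf^\kappa+v\cdot\nabla_xf^\kappa+\kappa\Lambda f^\kappa=Q_\kappa(f^\kappa,f^\kappa),\qquad f_0^\kappa=f_0 .
\end{equation}

\subsection{Smooth solutions}
\begin{proposition}\label{Ex}
Under {\bf(H)}, there is $\kappa_0>0$ such that for $\kappa\le\kappa_0$ equation \eqref{Lk} has a nonnegative classical solution on $[0,T]$ with
$$
\sup_{t\le T}\|f^\kappa_t-f_t\|_{42,n_0}\lesssim\kappa .
$$
\end{proposition}
\begin{proof}
Write $\|\cdot\|=\|\cdot\|_{42,n_0}$. Put $f^0:=f$. Given $f^j\ge0$, Lemma \ref{Lin} and \eqref{coef} provide a solution $f^{j+1}\ge0$ of
$$
(\partial_t+v\cdot\nabla_x+\kappa\Lambda)f^{j+1}=Q_\kappa(f^j,f^{j+1}),\qquad f^{j+1}_0=f_0 .
$$
The differences $g^j:=f^j-f$ satisfy
$$
(\partial_t+v\cdot\nabla_x+\kappa\Lambda)g^{j+1}=Q_\kappa(f^j,g^{j+1})+Q_\kappa(g^j,f)+(Q_\kappa-Q)(f,f)-\kappa\Lambda f .
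$$
By symmetry of $\kq_r$, we have $\|\kq_r*h-h\|_\infty\lesssim r\|h\|_{W^{2,\infty}}$. Hence the last two terms have norm $\lesssim\kappa$. Also $\|Q_\kappa(g^j,f)\|\lesssim\|g^j\|$. If $\sup_t\|g^j_t\|\le1$, Lemma \ref{Lin} thus gives
$$
\|g^{j+1}_t\|\le C_1\int_0^t(\|g_s^j\|+\kappa)\,\dd s
$$
with $C_1$ independent of $j$ and $\kappa$. For $\kappa\le\kappa_0:=\e^{-C_1T}$, induction yields $\|g^j_t\|\le\kappa(\e^{C_1t}-1)\le1$ for all $j$.

The difference $f^{j+2}-f^{j+1}$ solves a linear equation with source $Q_\kappa(f^{j+1}-f^j,f^{j+1})$. Therefore
$$
\|f^{j+2}_t-f^{j+1}_t\|_{0,n_0}\lesssim\int_0^t\|f^{j+1}_s-f^j_s\|_{0,n_0}\dd s .
$$
So $f^j$ converges in $\|\cdot\|_{0,n_0}$ and, by interpolation, in $C^2_b$, uniformly in time. The limit is the required solution.
\end{proof}

Since $\mathsf d\le2$ on probability measures, it suffices to prove Theorem \ref{Main} for $\kappa\le\kappa_0$. We assume this from now on and set
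$$
\tilde f:=\zeta_Mf^\kappa .
$$
Then $\tilde f\ge0$, $\|\tilde f_t\|_{42,4}\lesssim1$, and $\|\tilde f_t-f_t^\kappa\|_{2,4}\lesssim M^{4-n_0}\le\eps$. For a time-dependent family $m$, define its \emph{defect} by
\begin{equation}\label{def}
\cE_t[m]:=m_t-P_t^*\tilde f_0-\int_0^tP^*_{t-s}Q_\kappa(m_s,m_s)\,\dd s .
\end{equation}
Multiplication by $\zeta_M$ commutes with $P^*$. By \eqref{coef}, $\|\zeta_MQ_\kappa(f^\kappa,f^\kappa)-Q_\kappa(\tilde f,\tilde f)\|_{0,4}\lesssim\eps$. Hence
\begin{equation}\label{deff}
\sup_{t\le T}\|\cE_t[\tilde f]\|_{(0)}\lesssim\eps .
\end{equation}

\subsection{Stability against measure-valued perturbations}
Define
$$
\sD_su:=\sQ_{\tilde f_s}u+\mathscr R_su,\qquad
\mathscr R_su:=\zeta_{2M}\Big(\sum_{i,j}a^{ij}_\kappa*(u\,\partial_{v_i}\partial_{v_j}\tilde f_s)+c_\kappa[u\tilde f_s]\Big).
$$
For $g$ supported in $\{|v|\le2M\}$, this is the adjoint of the linearized collision operator:
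\begin{equation}\label{adj}
\la Q_\kappa(\tilde f_s,g)+Q_\kappa(g,\tilde f_s),u\ra=\la g,\sD_su\ra .
\end{equation}
As in \eqref{coef}, $\|\mathscr R_su\|_{n,0}\lesssim\|u\|_{n,0}$ for $n\le40$. For $s<t$ and a function $\eta$ of $v$, put
\begin{equation}\label{G}
G_s^{t,x_0,\eta}(x,v):=\kp_{\kappa(t-s)}\big(x_0-x-(t-s)v\big)\,\eta(v).
\end{equation}
Then $(\partial_s+\sL_0)G=0$ and $\la g,G_s^{t,x_0,\eta}\ra=\la P^*_{t-s}g(x_0),\eta\ra$.

The next lemma solves the backward linearized equation with a Dirac mass in $x$ as terminal datum. The loss is polynomial in $M$.

\begin{lemma}\label{Dual}
Let $t\le T$ and $x_0\in\T$. Let $\eta$ be supported in $\{|v|\le4M\}$ with $\|\eta\|_{C_b^{40}}\lesssim1$. Then there is a solution of
\begin{equation}\label{dual}
u_s=G^{t,x_0,\eta}_s+\int_s^tP_{\sigma-s}\sD_\sigma u_\sigma\,\dd\sigma,\qquad0\le s<t,
\end{equation}
such that $\sup_{s<t}\int_{\T}\|u_s(x,\cdot)\|_{C^9_b}\dd x\lp1$.
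\end{lemma}
\begin{proof}
Say that $w$ is of type $(j,k)$ if it is supported in $\{|v|\le4M\}$ and
$$
|\nabla_x^i\nabla_v^bw_s(x,v)|\lp(t-s)^{j-i}\,\kp_{t-s}(x-x_0),\qquad i+b\le k .
$$
By \eqref{ker}, $u^0:=G^{t,x_0,\eta}$ is of type $(0,40)$. The operator $\sD$ is local in $x$ and has bounded smooth coefficients, so it maps type $(j,k)$ to type $(j,k-2)$.

Let $\mathscr Iw(s):=\int_s^tP_{\sigma-s}w_\sigma\dd\sigma$. If $w$ is of type $(j,k)$, we may put the $x$-derivatives either on $w$ or on the kernel. By \eqref{sem},
$$
|\nabla_x^i\nabla_v^bP_{\sigma-s}w_\sigma|\lp(t-\sigma)^j\max\{t-\sigma,\sigma-s\}^{-i}\,\kp_{t-s}(x-x_0).
$$
Hence $\mathscr Iw$ is of type $(j+1,k)$. It follows that $u^j:=(\mathscr I\sD)^ju^0$ is of type $(j,40-2j)$ for $j\le13$. In particular $\sD u^{13}$ is of type $(13,12)$, so $\sup_s\|\sD_su_s^{13}\|_{10,0}\lp1$.

Now solve
$$
(\partial_s+\sL_0+\sQ_{\tilde f_s}+\mathscr R_s)r_s=-\sD_su^{13}_s,\qquad r_t=0,
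$$
by Lemma \ref{Lin} and Picard iteration in the bounded operator $\mathscr R$. The coefficients of $\sQ_{\tilde f}$ and the norm of $\mathscr R$ are bounded independently of $\eps$ and $\kappa$. Gronwall's inequality therefore gives $\sup_s\|r_s\|_{10,0}\lp1$. The function $u:=u^0+\dots+u^{13}+r$ has the stated properties.
\end{proof}

\begin{proposition}\label{Stab}
Let $t\le T$. Let $(m_s(x,\dd v))_{s\le t}$ be a measurable family of measures supported in $\{|v|\le M\}$ such that
$$
\sup_{s\le t}\|m_s\|_{(0)}\lp1,\qquad\sup_{s\le t}\|\cE_s[m]\|_{(7)}\lp\eps^{1/6},\qquad
\|m_s-\tilde f_s\|_{(40)}\le\eps^{1/8}\ \ (s<t).
$$
Then $\|m_t-\tilde f_t\|_{(40)}\lp\eps^{1/8+1/320}$.
\end{proposition}
\begin{proof}
Put $g:=m-\tilde f$, $\cE:=\cE[m]-\cE[\tilde f]$ and $J:=Q_\kappa(m,m)-Q_\kappa(\tilde f,\tilde f)$. Then
$$
g_s=\cE_s+h_s,\qquad h_s:=\int_0^sP^*_{s-\sigma}J_\sigma\,\dd\sigma,
$$
and $\|\cE_s\|_{(7)}\lp\eps^{1/6}$ by \eqref{deff}. Let $\|\eta\|_{C^{40}_b}\le1$, and let $u$ be given by Lemma \ref{Dual} for $\eta\zeta_{2M}$. Since $\|J_s\|_{(2)}\lp1$, we may use \eqref{dual}, Fubini's theorem and \eqref{adj} to get
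\begin{align*}
\la h_t(x_0),\eta\ra&=\int_0^t\big(\la J_s,u_s\ra-\la h_s,\sD_su_s\ra\big)\dd s\\
&=\int_0^t\big(\la\cE_s,\sD_su_s\ra+\la Q_\kappa(g_s,g_s),u_s\ra\big)\dd s .
\end{align*}
By Lemmas \ref{Neg} and \ref{Dual}, the last integrand is
$$
\lp\|\cE_s\|_{(7)}+\|g_s\|_{(40)}\|g_s\|_{(1)}\lp\eps^{1/6}+\eps^{1/8+1/320}.
$$
Take the supremum over $x_0$ and $\eta$, and add $\cE_t$.
\end{proof}

\section{Krylov's estimate and Zvonkin's transformation}\label{S4}

In this section $t\le T+1$ is fixed. To a configuration $\bz$ we associate its expected empirical measure after a free flight of duration $\tau$:
\begin{equation}\label{m}
m[\bz](x,\dd v):=\frac1N\sum_j\kp_{\kappa\tau}(x-x_j-\tau v_j)\,\delta_{v_j}(\dd v).
\end{equation}
By \eqref{ker} and \eqref{spr},
\begin{equation}\label{m0}
\|m[\bz]\|_{(0)}\lp1\quad\text{if $\bz$ is regular}.
\end{equation}

\subsection{The correctors}
\begin{definition}
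An \emph{envelope} is either $\omega\equiv1$ or $\omega_s(x)=\kp_{\tau+t-s}(x-x_0)$ with $x_0\in\T$. A smooth function $u$ on $[0,t]\times E$ is \emph{dominated by $\omega$ at $v$} if
$$
\big(|u_s|_3+\tau|\partial_su_s|_3+\tau|\nabla_xu_s|_3\big)(x,v)\le\omega_s(x)\quad\text{for all $s\le t$ and $x\in\T$}.
$$
\end{definition}
By \eqref{cau}, an envelope satisfies $\omega\lesssim\tau^{-3}$ and
\begin{equation}\label{env}
\begin{gathered}
\kp_\sigma*\omega_{s+\sigma}=\omega_s,\qquad\kp_\tau*\omega_s\lesssim\omega_s,\\
\omega_{s'}(x')\lesssim\omega_s(x)\quad\text{if }|s-s'|,|x-x'|\le\tau .
\end{gathered}
\end{equation}

The first corrector solves the two-particle backward Kolmogorov equation with the force as its source:
$$
H_s(z,z'):=K(x-x')\cdot\nabla_vu_s(z),\qquad U_s:=\int_0^{t-s}P_\sigma H_{s+\sigma}\,\dd\sigma .
$$
The action of the force on $U$ produces the kernels
\begin{align*}
\Xi^2_s(z,z')&:=K(x-x')\cdot(\nabla_v-\nabla_{v'})U_s(z,z'),\\
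\Xi^3_s(z,z',z'')&:=\big(K(x-x'')\cdot\nabla_v+K(x'-x'')\cdot\nabla_{v'}\big)U_s(z,z').
\end{align*}
The second corrector is
$$
Y^k_s:=\int_0^{\tau\wedge(t-s)}P_\sigma\Xi^k_{s+\sigma}\,\dd\sigma,\qquad k=2,3.
$$
For $s\ne t-\tau$ we thus have
\begin{equation}\label{kol}
(\partial_s+\sL_0)U_s=-H_s,\qquad(\partial_s+\sL_0)Y^k_s=-\Xi_s^k+\one_{s<t-\tau}P_\tau\Xi^k_{s+\tau}.
\end{equation}

For a kernel $G$ on $E^k$ let
$$
[G](z):=\sup\int|G(z,z_2,\dots,z_k)|\,\lambda_2(\dd z_2)\cdots\lambda_k(\dd z_k),
$$
where the supremum runs over all $1$-spread measures $\lambda_2,\dots,\lambda_k$. Convolution with $\kp_\sigma$ preserves such measures. So, for fixed $v$,
\begin{equation}\label{prop}
[G](\cdot,v)\le\omega_{s+\sigma}\quad\Longrightarrow\quad\big[\kp_\sigma*|G|\big](\cdot,v)\le\omega_s .
\end{equation}

\begin{lemma}[Krylov-type estimate]\label{Kry}
Let $|v|\le M$, and let $u$ be dominated by $\omega$ at $v$. Then at $z=(x,v)$, for $j=0,1$ and $k=2,3$,
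\begin{equation}\label{kry}
\begin{gathered}
\big[|\nabla_x^jU_s|_2\big]\lp\eps^{1/2-j}\omega_s(x),\qquad
\big[|\nabla_x^j\Xi^k_s|_1\big]\lp\eps^{-j}\omega_s(x),\\
\big[|\nabla_x^jY^k_s|_1\big]\lp\tau\eps^{-j}\omega_s(x),
\end{gathered}
\end{equation}
where $\nabla_x$ is the gradient in all position variables. For $s\le t-\tau$,
\begin{equation}\label{three}
[P_\tau\Xi^3_{s+\tau}]\lp\frac\eps\tau\,\omega_s(x).
\end{equation}
Suppose moreover that $u$ is dominated at every $|v|\le M$. Then \eqref{kry} also holds when any other argument, with velocity bounded by $M$, is frozen in place of the first, provided that $\omega_s(x)$ is replaced by $\tau^{-3}$.
\end{lemma}
\begin{proof}
We use the two bounds in \eqref{scal}. On the one hand, $|H_s|_2\lesssim\eps^{-1/2}\one_{|x-x'|<\eps}\,\omega_s(x)$. On the other hand,
$$
H_s=\sqrt\eps\,\Div_{x'}\big(\phi_\eps(x-x')\nabla_vu_s(z)\big).
$$
Applying \eqref{sem} to each representation gives
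$$
|P_\sigma H_{s+\sigma}|_2\lp\frac{\sqrt\eps}{\eps+\sigma}\ \kp_\sigma*\big(\one_{|x-x'|<\eps}\,\omega_{s+\sigma}(x)\big).
$$
Now use \eqref{prop} and $\int_0^{T+1}(\eps+\sigma)^{-1}\dd\sigma\lp1$. This proves the bound on $U$ for $j=0$. A position derivative commutes with $P_\sigma$. It either replaces $\phi$ by $\eps^{-1}\partial\phi$, or falls on $u$ at a cost $\tau^{-1}\le\eps^{-1}$. This gives the case $j=1$.

For a $1$-spread measure $\lambda$,
$$
\|\nabla^jK\|_\infty+\sup_y\int|\nabla^jK(y-x'')|\,\lambda(\dd z'')\lesssim\eps^{-1/2-j}.
$$
The bounds on $\Xi^k$ follow, by integrating in $z''$ first when $k=3$. The bounds on $Y^k$ then follow from \eqref{sem} and \eqref{prop}. For \eqref{three}, write
$$
\Xi^3=\sqrt\eps\,\Div_{x''}\big(\phi_\eps(x-x'')\nabla_vU+\phi_\eps(x'-x'')\nabla_{v'}U\big)
$$
and apply \eqref{sem} with one derivative. This gives the factor $\sqrt\eps\cdot\tau^{-1}\cdot\sqrt\eps$.

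For the last statement, replace $\omega$ by its upper bound $C\tau^{-3}$. The majorant of $U$ obtained above is then symmetric in $(z,z')$, so either argument can be frozen. If $z''$ is frozen in $\Xi^3$, integrate first in the argument of $U$ that does not occur in $K$, and then in the other one. The remaining steps are unchanged.
\end{proof}

\subsection{Emergence of the collision operator}
\begin{lemma}\label{Pair}
Let $|v|,|v'|\le M$, let $u$ be dominated by $\omega$ at $v$, and let $s\le t-\tau$. Then
$$
\Big|N\int_{\T}\Xi_s^2(z,z')\,\dd x'-(\nabla_v-\nabla_{v'})\cdot\big(a_\kappa(v-v')\nabla_vu_s(z)\big)\Big|\lp\frac\eps\tau\,\omega_s(x).
$$
\end{lemma}
\begin{proof}
Let
$$
R(y):=N\int_{\T}K(y')\otimes K(y'+y)\,\dd y'=\eps^{-1}\sum_{n\in\mathbb Z^3}R_1\Big(\frac{y+n}\eps\Big).
$$
For a function $h(\xi,v)$ on $\R^3\times\R^3$ put
$$
\mathscr T_\sigma h:=(\nabla_v-\nabla_{v'})\cdot\iint\kq_{\kappa\sigma}(\xi-\sigma v)\,\kq_{\kappa\sigma}(\xi'-\sigma v')\,R(\xi-\xi')\nabla_vh(\xi,v)\,\dd\xi\,\dd\xi'.
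$$
By the definition of $U$,
$$
N\int\Xi^2_s\,\dd x'=\int_0^{t-s}\mathscr T_\sigma h_\sigma\,\dd\sigma,\qquad h_\sigma(\xi,v):=u_{s+\sigma}(x+\xi,v).
$$
We have $\|R\|_\infty\lesssim\eps^{-1}$ and $\|R\|_{L^1(\T)}\lesssim\eps^2$. Using \eqref{ker} and integrating in $\xi'$ first, we get for $\sigma\le T+1$
\begin{equation}\label{Ts}
|\mathscr T_\sigma h|\lp\frac{\eps^2}{(\eps+\sigma)^3}\int\kq_\sigma(\xi)\,|h|_2(\xi,v)\,\dd\xi .
\end{equation}
By \eqref{env}, the times $\sigma>\tau$ therefore contribute $\lp(\eps/\tau)^2\omega_s(x)$.

For $\sigma\le\tau$ we replace $h_\sigma$ by $\bar h(\xi,v):=u_s(x,v)$. If $|\xi|\le\tau$, then $|h_\sigma-\bar h|_2\lesssim\tau^{-1}(\sigma+|\xi|)\omega_s(x)$. If $|\xi|>\tau$, then $\kq_\sigma(\xi)\le4(\sigma/\tau)\kq_\tau(\xi)$. Together with \eqref{env}, this gives
$$
\int\kq_\sigma(\xi)\,|h_\sigma-\bar h|_2\,\dd\xi\lesssim\frac\sigma\tau\Big(1+\log\frac\tau\sigma\Big)\omega_s(x).
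$$
By \eqref{Ts}, the replacement costs $\lp(\eps/\tau)\omega_s(x)$.

Finally, $\int_0^\tau\mathscr T_\sigma\bar h\,\dd\sigma=(\nabla_v-\nabla_{v'})\cdot(\tilde a(v-v')\nabla_vu_s(z))$, where
$$
\tilde a(w):=\int_0^\tau\!\!\int\kq_{2\kappa\sigma}(y-\sigma w)R(y)\,\dd y\,\dd\sigma .
$$
This differs from \eqref{ak} in two ways. The times $\sigma>\tau$ are missing, and they contribute $\lp\int_\tau^\infty\eps^2\sigma^{-3}\dd\sigma\le(\eps/\tau)^2$. The terms $n\ne0$ of $R$ are present, and they contribute $\lp\eps^2$ for $|w|\le2M$. A derivative in $w$ costs $C/\kappa$ in both cases. Hence $|\tilde a-a_\kappa|+|\nabla(\tilde a-a_\kappa)|\lp(\eps/\tau)^2$ for $|w|\le2M$, and the lemma follows.
\end{proof}

For a kernel $G$ on $E^k$, let $G\{i\}(\bz)$ be the sum of $G(z_i,z_{j_2},\dots,z_{j_k})$ over all indices such that $i,j_2,\dots,j_k$ are distinct. On regular configurations, $|G\{i\}|\lp[G](z_i)$. Define
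$$
\cC^i_s:=U_s\{i\}+Y^2_s\{i\}+Y^3_s\{i\}.
$$
This function depends linearly on $u$.

\begin{proposition}[Zvonkin's transformation]\label{Zv}
Suppose that $(\partial_s+\sL_0)u=0$. Let $\bz$ be regular, put $m=m[\bz]$, and let $u$ be dominated by $\omega$ at $v_i$. Then $|\cC^i_s(\bz)|\lp\sqrt\eps\,\omega_s(x_i)$, and for $s\ne t-\tau$,
\begin{multline*}
\Big|(\partial_s+\sL)\big(u_s(z_i)+\cC^i_s\big)-\one_{s\le t-2\tau}\,(P_\tau\sQ_mu_{s+\tau})(z_i)\Big|\\
\lp\big(\eps^{1/6}+\one_{s>t-2\tau}\big)\,\omega_s(x_i).
\end{multline*}
In the term $P_\tau\sQ_mu_{s+\tau}$, the family $m$ is held fixed.
\end{proposition}
\begin{proof}
The first bound follows from \eqref{kry} and $\tau\le\sqrt\eps$. We have $\sA u_s(z_i)=H_s\{i\}$. Since $K$ is odd, we also have $\sA U_s\{i\}=\Xi_s^2\{i\}+\Xi_s^3\{i\}$. Hence \eqref{kol} gives the identity
\begin{multline*}
(\partial_s+\sL)\big(u_s(z_i)+\cC^i_s\big)=\sA\big(Y^2_s\{i\}+Y_s^3\{i\}\big)\\
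+\one_{s<t-\tau}\big((P_\tau\Xi^2_{s+\tau})\{i\}+(P_\tau\Xi^3_{s+\tau})\{i\}\big).
\end{multline*}
By \eqref{force} and \eqref{kry}, the first term on the right is $\lp\tau\eps^{-1/2}\omega_s(x_i)=\eps^{1/6}\omega_s(x_i)$. By \eqref{three}, the three-body term is $\lp\eps^{1/3}\omega_s(x_i)$. The two-body term is $\lp\omega_s(x_i)$, which settles the case $s>t-2\tau$.

Let $s\le t-2\tau$. The two-body term equals $P_\tau\Theta(z_i)$, where
$$
\Theta(z):=\sum_{j\ne i}\int\kp_{\kappa\tau}(x'-x_j-\tau v_j)\,\Xi^2_{s+\tau}\big(z,(x',v_j)\big)\dd x' .
$$
At $z=(x,v_i)$ we modify $\Theta$ in three steps.
\begin{enumerate}[(i)]
\item Replace $x'$ by $x$ in $\kp_{\kappa\tau}$. On the support of $\Xi^2$ we have $|x-x'|<\eps\le\kappa\tau$, so the relative change of the kernel is $\lesssim\eps/(\kappa\tau)$. By \eqref{spr} and \eqref{kry}, the error is $\lp(\eps/\tau)\omega_{s+\tau}(x)$.
\item Evaluate the integral in $x'$ by Lemma \ref{Pair}. By \eqref{m0}, the error has the same bound.
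\item Add the term $j=i$ to the resulting sum. Its size is $\lp N^{-1}\tau^{-3}\omega_{s+\tau}(x)=\eps\,\omega_{s+\tau}(x)$.
\end{enumerate}
By \eqref{Qg} and \eqref{m}, we obtain $|\Theta-\sQ_mu_{s+\tau}|(x,v_i)\lp\eps^{1/3}\omega_{s+\tau}(x)$. Apply $P_\tau$ and use \eqref{env}.
\end{proof}

\section{Weak-coupling limit: Proof of Theorem \ref{Main}}\label{S5}

Write $Z_t=(Z^1_t,\dots,Z_t^N)$ and $m_t:=m[Z_t]$. We call an event \emph{negligible} if its probability is $O(\eps^D)$ for every $D$, uniformly in $\kappa$. Let $\theta$ be the first time $t\in[0,T]$ at which one of the following holds, with $\theta=\infty$ if there is no such time:
\begin{enumerate}[(a)]
\item some closed ball of radius $\eps$ contains at least $M$ particles;
\item $\max_i|V_t^i|\ge M$;
\item $\|m_t-\tilde f_t\|_{(40)}\ge\eps^{1/8}$.
\end{enumerate}
These are closed conditions on $(t,Z_t)$. Hence $\theta$ is a stopping time, and by right continuity one of them holds at time $\theta$ if $\theta\le T$.

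Put $\bar\theta:=\theta\wedge T$, and let $\Omega_0$ be the event that (a) and (b) fail at time $0$. Velocities are continuous, and only one particle jumps at a time. So on $\Omega_0$ the configurations $Z_s$ and $Z_{s-}$ are regular for all $s\le\bar\theta$, including $s=\bar\theta$.

\subsection{Dense clusters and fast particles}
\begin{lemma}\label{La}
The event that $\theta\le T$ and {\rm(a)} holds at time $\theta$ is negligible.
\end{lemma}
\begin{proof}
Fix $t\le T$ and $x_0\in\T$, and put $t_0:=(t-\tau)^+$. For $s\in[t_0,t]$ define
$$
w_s(z):=\eps^3\kp_{\eps+\kappa(t-s)}\big(x_0-x-(t-s)v\big),\qquad\Pi_s(\bz):=\prod_i\big(1+w_s(z_i)\big).
$$
Since $w_s=P_{t-s}w_t$, we have $(\partial_s+\sL_0)\Pi=0$. By \eqref{cau}, $|\nabla_vw|\lesssim\kappa^{-1}w$. On regular configurations, \eqref{spr} gives $\sum_iw_s(z_i)\lp1$. Together with \eqref{force}, this yields $|\sA\Pi|\lp\eps^{-1/2}\Pi$. Thus $|\sA\Pi|\le\tau^{-1}\Pi$ by \eqref{gam}.

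Let $\Omega_1:=\{\theta>t_0\}$ if $t>\tau$, and let $\Omega_1$ be the whole space otherwise. It\^o's formula gives
$$
\E\big[\one_{\Omega_1}\Pi_{t\wedge\theta}(Z_{t\wedge\theta})\big]\le\e\,\E\big[\one_{\Omega_1}\Pi_{t_0}(Z_{t_0})\big].
$$
The right side is bounded. Indeed, if $t>\tau$, then (c) fails at time $t_0$ on $\Omega_1$. Testing with $\eta=1$, we get
$$
\log\Pi_{t_0}(Z_{t_0})\le\sum_iw_{t_0}(Z^i_{t_0})=\int\kp_\eps(x_0-x)\,m_{t_0}(x,\R^3)\,\dd x\lesssim1 .
$$
If $t\le\tau$, then $\E\Pi_0(Z_0)=(1+\la f_0,w_0\ra)^N\le(1+C/N)^N$.

Let $x_0$ range over an $\eps$-net of $\T$, and let $t$ range over a grid of $[0,T]$ of mesh at most $\eps/M$ that contains $0$ and $T$. Suppose that (a) holds at time $\theta$. Take the first grid time $t\ge\theta$, and a point $x_0$ within $\eps$ of the centre of the ball. Then $\Omega_1$ occurs, and $(t-\theta)|V^i_\theta|\le\eps$ for all $i$. So $w_\theta(Z^i_\theta)\ge c_0>0$ for every particle in the ball, and $\Pi_\theta(Z_\theta)\ge(1+c_0)^M$. By Markov's inequality and a union bound, the probability of this event is $\lesssim\eps^{-5}(1+c_0)^{-M}$.
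\end{proof}

\begin{lemma}\label{Lb}
The event that $\theta\le T$ and {\rm(b)} holds at time $\theta$ is negligible. So is $\Omega_0^c$.
\end{lemma}
\begin{proof}
The claim for $\Omega_0^c$ follows from Lemma \ref{La} and the moments of $f_0$. For $s<\bar\theta$, condition (c) fails, so
$$
\|A_\kappa[m_s-\tilde f_s]\|_\infty+\|b_\kappa[m_s-\tilde f_s]\|_\infty\lp\eps^{1/8}.
$$
By \eqref{coef} and \eqref{gam}, $A_\kappa[m_s]$ and $b_\kappa[m_s]$ are then bounded by a constant independent of $M$.

Fix $l\ge1$ and $i$. Take $u=\la v\ra^l$, $\omega\equiv1$ and terminal time $T+1$. For a given value of $v_i$, the function $u/(C_l\la v_i\ra^l)$ is dominated at $v_i$. By Proposition \ref{Zv} and linearity, the function $\Psi_s:=\la v_i\ra^l+\cC^i_s$ satisfies, on $\Omega_0$ and for small $\eps$,
$$
\tfrac12\la V_s^i\ra^l\le\Psi_s(Z_s)\le2\la V_s^i\ra^l\quad(s\le\bar\theta),\qquad
(\partial_s+\sL)\Psi_s(Z_s)\lesssim\Psi_s(Z_s)\quad(s<\bar\theta).
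$$
It\^o's formula and Gronwall's inequality give $\E[\one_{\Omega_0}\la V^i_{\bar\theta}\ra^l]\le C'_l$. Hence
$$
\PP\big(\Omega_0,\ \max_i|V^i_{\bar\theta}|\ge M\big)\le C_l'NM^{-l}.
$$
Since $l$ is arbitrary, the proof is finished.
\end{proof}

\subsection{The equation for the empirical measure}
\begin{lemma}\label{Lc}
Outside a negligible event, $\sup_{t\le\bar\theta}\|\cE_t[m]\|_{(7)}\lp\eps^{1/6}$.
\end{lemma}
\begin{proof}
We work on $\Omega_0$, which is determined at time $0$. The proof has three steps.

{\bf(Step 1).} Fix $t_1\le T$, $x_1\in\T$ and $\eta\in C_b^\infty(\R^3)$ with $\|\eta\|_{C^3_b}\le1$. Put $u_s:=G_s^{t_1+\tau,x_1,\eta}$ for $s\le t_1$. By \eqref{ker}, and up to a factor $\lp1$, $u$ is dominated by $\omega_s=\kp_{\tau+t_1-s}(\cdot-x_1)$ at all $|v|\le M$. Form the correctors with terminal time $t_1$, and let
$$
\Phi_s:=\Phi_s'+\Phi_s'',\qquad\Phi'_s:=\frac1N\sum_iu_s(z_i),\qquad\Phi''_s:=\frac1N\sum_i\cC^i_s .
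$$
The process $\mathcal N_s:=\Phi_s(Z_s)-\Phi_0(Z_0)-\int_0^s(\partial_r+\sL)\Phi_r(Z_r)\dd r$, stopped at $t_1\wedge\theta$, is a martingale.

Let $\Delta_l^y$ denote the increment of a function when $x_l$ is replaced by $x_l+y$. We bound the increment of each summand either by the sum of its two absolute values, or by integrating its gradient along the segment. Translates of spread measures are spread, and $N^{-1}\tau^{-3}=\eps$. So Lemma \ref{Kry} and \eqref{spr} give, on regular configurations,
\begin{align*}
\max_l|\Delta^y_l\Phi'|&\lp\eps\,(1\wedge|y|/\tau),&\sum_l|\Delta^y_l\Phi'|&\lp1\wedge|y|/\tau,\\
\max_l|\Delta^y_l\Phi''|&\lp\eps^{3/2}(1\wedge|y|/\eps),&\sum_l|\Delta^y_l\Phi''|&\lp\eps^{1/2}(1\wedge|y|/\eps).
\end{align*}
The bound on $\max_l|\Delta_l^y\Phi''|$ uses the last statement of Lemma \ref{Kry}.

The L\'evy measure of $\kappa L$ is $\kappa\pi^{-2}|y|^{-4}\dd y$, and $\int(1\wedge|y|/r)^2|y|^{-4}\dd y=C/r$. Thus the jumps of $\mathcal N$ are bounded by some deterministic $J\lp\eps$. Its predictable quadratic variation is bounded by some deterministic $W\lp\eps/\tau+\eps\lesssim\eps^{1/3}$. Bernstein's inequality for martingales \cite[Lemma 2.1]{vG} states that
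$$
\PP(\sup|\mathcal N|\ge\lambda)\le2\exp\Big(-\frac{\lambda^2}{2(W+J\lambda)}\Big).
$$
With $\lambda=M(\sqrt W+J)$, we get $\sup|\mathcal N|\lp\eps^{1/6}$ except with probability $2\e^{-M/4}$.

At time $0$ we have $\|u_0\|_\infty\lp\tau^{-3}$ and $\la f_0,|u_0|\ra\lesssim1$. The same inequality for independent variables gives $|\la\mu_0^N-f_0,u_0\ra|\lp\eps^{1/2}$, with the same bound on the exceptional probability. Since $|\partial_tP_t^*f_0|\lesssim\la v\ra^{-4}$, we also have
$$
|\la f_0,u_0\ra-\la P^*_{t_1}\tilde f_0(x_1),\eta\ra|\lesssim\tau .
$$

{\bf(Step 2).} We average Proposition \ref{Zv} over $i$. On regular configurations $N^{-1}\sum_i\omega_s(x_i)\lp1$. Moreover $u_{s+\tau}=G_s^{t_1,x_1,\eta}$, and by \eqref{m},
$$
\frac1N\sum_i(P_\tau\sQ_{m_s}u_{s+\tau})(Z^i_s)=\la m_s,\sQ_{m_s}u_{s+\tau}\ra=\la Q_\kappa(m_s,m_s),G_s^{t_1,x_1,\eta}\ra .
$$
Outside the exceptional events of Step 1, we therefore have for all $t\le\bar\theta$ with $t\in[t_1-\tau,t_1]$,
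\begin{multline}\label{grid}
\Big|\la\mu^N_t,G_t^{t_1+\tau,x_1,\eta}\ra-\la P^*_{t_1}\tilde f_0(x_1),\eta\ra\\
-\int_0^{(t_1-2\tau)^+}\la Q_\kappa(m_s,m_s),G_s^{t_1,x_1,\eta}\ra\,\dd s\Big|\lp\eps^{1/6}.
\end{multline}
Let $(t_1,x_1)$ range over a grid of $[0,T]\times\T$ of mesh $\eps^{10}$ whose times include $T$. Outside a negligible event, \eqref{grid} holds at all grid points.

Given $t\le\bar\theta$ and $x_0\in\T$, choose a neighbouring grid point with $t_1\ge t$. Replace $(t_1,x_1)$ by $(t,x_0)$ in \eqref{grid}, except in the upper limit of integration. All the kernels $G$ involved have flight times at least $\tau$. By \eqref{ker}, \eqref{bil}, \eqref{m0} and the smoothness of $f_0$, the change is $\lp\eps^{10}\tau^{-4}$. Extending the integral up to $t$ costs $\lp\tau$. Since $\la\mu_t^N,G_t^{t+\tau,x_0,\eta}\ra=\la m_t(x_0),\eta\ra$, we conclude that
\begin{equation}\label{one}
\sup_{t\le\bar\theta}\sup_{x_0}|\la\cE_t[m](x_0),\eta\ra|\lp\eps^{1/6}\|\eta\|_{C^3_b}.
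\end{equation}
The exceptional probability is $O(\eps^D)$ for every $D$, uniformly in $\eta$.

{\bf(Step 3).} Outside a negligible event, \eqref{one} holds simultaneously for all $\eta=\e^{{\rm i}\xi\cdot v}$ with $\xi\in(2M)^{-1}\mathbb Z^3$ and $|\xi|\le\eps^{-1}$. For larger $\xi$ we use $\|\cE_t[m]\|_{(2)}\lp1$, which follows from \eqref{bil} and \eqref{m0}.

If $\|\eta\|_{C^7_b}\le1$, expand $\eta\zeta_{2M}$ in a Fourier series on $[-2\pi M,2\pi M]^3$. Its coefficients are $O(\la\xi\ra^{-7})$. Since $\cE_t[m]$ is supported in $\{|v|\le2M\}$,
$$
|\la\cE_t[m](x_0),\eta\ra|\lp\eps^{1/6}\sum_{\xi}\la\xi\ra^{-4}+\sum_{|\xi|>1/\eps}\la\xi\ra^{-5}\lp\eps^{1/6}.
$$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Discard the negligible events of Lemmas \ref{La}--\ref{Lc}, and suppose that $\theta\le T$. Then (c) must hold at time $\theta$. On the other hand, Proposition \ref{Stab} applies pathwise with $t=\theta$, by \eqref{m0}, Lemma \ref{Lc} and the definition of $\theta$. With \eqref{gam}, it gives
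$$
\|m_\theta-\tilde f_\theta\|_{(40)}\lesssim\eps^{1/8+1/320-1/700}.
$$
For small $\eps$ this contradicts (c). Hence $\theta=\infty$.

Now let $t\le T$. By \eqref{m},
$$
\mathsf d(\mu_t^N,m_t)\lesssim\int\big(1\wedge(\tau M+|y|)\big)\,\kq_{\kappa\tau}(y)\,\dd y\lp\tau .
$$
By \eqref{interp}, $\mathsf d(m_t,\tilde f_t)\le\|m_t-\tilde f_t\|_{(1)}\lp\eps^{1/320}$. By \eqref{gam}, both bounds are $\lesssim\eps^{1/700}\le\eps^\gamma\le\kappa$. Finally, Proposition \ref{Ex} gives $\mathsf d(\tilde f_t,f_t)\lesssim\kappa+\eps$. This proves the estimate for small $\eps$. The remaining values of $N$ are covered by increasing $C_D$.

The particles are exchangeable, so the convergence of the marginals follows from that of the empirical measure \cite[Proposition I.2.2]{Sz}.
\end{proof}

\section{Applications to large data and long times}\label{S6}

We describe three situations in which {\bf(H)} holds. In each of them $f_0$ is a probability density in the Schwartz class.

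\begin{example}[Arbitrary data]
Run the iteration in the proof of Proposition \ref{Ex} with $\kappa=0$, starting from the time-independent function $f_0$. By Lemma \ref{Lin} and \eqref{coef}, the bound $\|f^j_t\|_{n_0,n_0}\le2C_0\|f_0\|_{n_0,n_0}$ is preserved on an interval $[0,T]$ with $T=T(\phi,f_0)>0$. The iterates converge as before, so {\bf(H)} holds on this interval. The density may vanish on open sets.
\end{example}

\begin{example}[Homogeneous data]
Let $f_0$ be independent of $x$ and bounded by a Maxwellian. Guillen and Silvestre \cite{GS} proved that \eqref{Lan} then has a global smooth solution, which lies in the Schwartz class for positive times. Bounded solutions of finite energy are unique \cite{Fo}, so near $t=0$ it coincides with the solution of the previous example. Theorem \ref{Main} thus applies for every $T$, however far $f_0$ is from equilibrium.
\end{example}

\begin{example}[Inhomogeneous data near equilibrium]
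Let $f_0=\mathcal M+\sqrt{\mathcal M}h_0$, where $\mathcal M$ is the global Maxwellian with the same mass, momentum and energy as $f_0$. For each $n\ge8$, Guo \cite{Gu} proved that if $h_0$ is small in his weighted Sobolev norm of order $n$, then the solution is global and this norm stays bounded. With $n=n_0+4$, Sobolev's embedding gives {\bf(H)} for every $T$.
\end{example}

\appendix
\section{An auxiliary lemma}

The following is Oleinik's estimate for degenerate parabolic equations (see \cite[Section 3.2]{SV}). We give the proof to account for the transport and nonlocal terms.

\begin{lemma}\label{Lin}
Let $n\ge3$, $l\ge0$ and $\kappa\in[0,1]$. Let $A,b,c,S$ be continuous on $[0,T]\times E$, with $A$ symmetric and nonnegative. Suppose that
$$
\sup_t\big(\|A_t\|_{n,0}+\|b_t\|_{n,0}+\|c_t\|_{n,0}\big)\le\Gamma,\qquad\|u_0\|_{n,l}+\sup_t\|S_t\|_{n,l}<\infty .
$$
Then the equation
$$
\partial_tu=\pm v\cdot\nabla_xu-\kappa\Lambda u+A:\nabla_v^2u+b\cdot\nabla_vu+cu+S
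$$
has a unique bounded classical solution with initial value $u_0$. It is nonnegative if $u_0,S\ge0$. For $j\in\{0,n\}$,
$$
\|u_t\|_{j,l}\le C_0\,\e^{Ct}\Big(\|u_0\|_{j,l}+\int_0^t\|S_s\|_{j,l}\,\dd s\Big),
$$
where $C_0=C_0(n,l)$ and $C=C(n,l,\Gamma)$.
\end{lemma}
\begin{proof}
Conjugation by $\la v\ra^l$ changes only $b$ and $c$, so we may take $l=0$. At a maximum in $x$ we have $\Lambda u\ge0$. The maximum principle therefore holds, with barrier $\e^{Ct}\la v\ra$. It gives uniqueness, positivity and the case $j=0$.

Mollify the coefficients and the data, and replace $A$ by $A+\delta\mathbb I$. Then $\sqrt A$ is smooth, and the Feynman--Kac formula gives a solution with bounded derivatives of all orders in $(x,v)$. By Duhamel's principle it suffices to estimate this solution for $S=0$.

Let $\mathscr B$ be the operator on the right side of the equation, without $c$ and $S$. Put
$$
w:=\sum_{|\alpha|\le n}(\partial^\alpha u)^2,\qquad
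I:=\sum_{|\alpha|\le n}\nabla_v\partial^\alpha u\cdot A\nabla_v\partial^\alpha u .
$$
We differentiate the equation and use $\Lambda(h^2)\le2h\Lambda h$. This gives
$$
(\partial_t-\mathscr B)w\le-2I+Cw+C\sqrt w\sum_{i=1}^6\sum_{|\alpha|=n-1}|\partial_iA:\nabla_v^2\partial^\alpha u| .
$$
Oleinik's inequality \cite[Lemma 3.2.3]{SV} states that
$$
(\partial_iA:Y)^2\le C\|\partial_i^2A\|_\infty\operatorname{tr}(YAY)
$$
for every symmetric matrix $Y$. So the last double sum is at most $C\sqrt I$, and $(\partial_t-\mathscr B)w\le Cw$. The maximum principle gives the case $j=n$, uniformly in the regularization. Since $n\ge3$, the Arzel\`a--Ascoli theorem yields a classical solution in the limit, with the same bound.
\end{proof}

\end{document}
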